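\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcounter{thm}[section]
\renewcommand{\thethm}{\thesection.\arabic{thm}}
\newenvironment{thm}[1]{\par\medskip\noindent\refstepcounter{thm}\textbf{\thethm. #1.}\itshape}{\par\medskip}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\qeds}{\hfill$\square$\par\medskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Mirror complements are negatively curved}
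\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the complement of the mirrors of any finite complex reflection group carries a complete Riemannian metric of negative sectional curvature.
On the projectivized complement of an irreducible group the volume can be made finite.
Thus every complex braid group acts properly on a Hadamard manifold, and the asphericity theorems of Deligne and Bessis follow from the Cartan--Hadamard theorem.
The construction also applies to arrangements in closed complex hyperbolic manifolds.
\end{abstract}

This note was prompted by the postscript of \cite{PP26}, where Dmitri Panov and Anton Petrunin propose to study braid spaces by varying the masses of the strings.
We vary the cone angles along the mirrors instead.

Let $G$ be a finite group generated by complex reflections of a Hermitian space $V\ne0$.
Denote by $W$ the complement of its mirrors, by $\PP W$ the image of $W$ in the projective space, and by $\tilde W$ the universal cover of $W$.
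The fundamental group of $W/G$ is the \emph{braid group} of $G$.
If $G$ is the symmetric group, then the completion of $\tilde W$ in the flat metric is the braid space of \cite{PP26}.

The conjectures of Ruth Charney and Michael Davis \cite{CD95}, Daniel Allcock \cite{allcock}, and Panov and Petrunin \cite{PP16} predict that this completion, or its real part, is $\CAT(0)$.
For cases of low rank see \cite{CD93,charney,PP16}; geodesic loops in braid spaces are excluded in \cite{PP26}.
These conjectures were meant to explain asphericity by curvature.
The asphericity of $W$ itself was proved by Pierre Deligne \cite{deligne} for real groups, and the complex case was completed by David Bessis \cite{bessis}.

The completion is not locally compact, and the braid group acts on it with infinite stabilizers.
We show that, with another metric, no completion is needed.

\begin{thm}{Main theorem}\label{thm:main}
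For every finite complex reflection group, $W$ admits a complete Riemannian metric with sectional curvature at most $-1$.
If the group is irreducible and $\dim V\ge2$, then $\PP W$ admits a complete Riemannian metric of finite volume and negative sectional curvature.
\end{thm}

In particular, $W$ is aspherical, by an argument that is the same for all groups.
Inducing the action of $\pi_1W$, we get a proper isometric action of the braid group on the Hadamard manifold $\tilde W^{|G|}$.
This applies to all Artin groups of spherical type.
In general the finite-volume metric cannot have pinched negative curvature: for the symmetric group $\PP W$ is a moduli space of punctured spheres, and such metrics on it were excluded by Jeffrey Brock and Benson Farb \cite{BF}.

\begin{thm}{Ball-quotient theorem}\label{thm:ball}
Let $H_1,\dots,H_m$ be closed embedded totally geodesic complex hypersurfaces in a closed complex hyperbolic manifold.
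Suppose that at each point their tangent hyperplanes are the mirrors of a finite unitary reflection group.
Then the complement of $H_1\cup\dots\cup H_m$ admits a complete Riemannian metric of finite volume and negative sectional curvature.
\end{thm}

For disjoint hypersurfaces this is due to Igor Belegradek \cite{belegradek}.
Real hyperbolic analogs were obtained by Koji Fujiwara \cite{fujiwara} for disjoint submanifolds, and by Uwe Abresch and Viktor Schroeder \cite{AS} for orthogonal ones; see also \cite{BH,CLMM}.
The new difficulty is that the mirrors meet at oblique angles.

We use the flat cone metrics on $V$ constructed by Wim Couwenberg, Gert Heckman, and Eduard Looijenga \cite{CHL}; for the symmetric group they go back to Deligne--Mostow and Thurston \cite{thurston}.
These \emph{Dunkl cones} have angle $2\pi(1-\kappa)$ around each mirror; the number $\kappa$ is called the \emph{weight}.
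Informally, a space has \emph{Dunkl singularities} if its normal cones are products of Dunkl cones with a common positive weight.
The definition is given in Section~\ref{sec:main}, where both theorems are deduced from the next one.

\begin{thm}{Completion theorem}\label{thm:completion}
The regular set of a compact negatively curved space with Dunkl singularities admits a complete Riemannian metric of finite volume and negative sectional curvature.
\end{thm}

The key fact is that the link of a Dunkl cone strictly shrinks when the weight grows (\ref{thm:shrinking}); it comes from Hodge theory on a punctured line.
Because of it, we can let the weight grow slowly as we approach a singularity without creating positive curvature.
Eventually each cone becomes so narrow that its vertex can be blown up.
The singular set is then a divisor with normal crossings, and we push it to infinity.

Slow changes of a metric along the radius were used in \cite{GT,FJ}, and the order of the blow-ups is that of \cite{DP}.

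\section{Main theorem}\label{sec:main}

\parbf{Tame spaces.}
The following definitions go by induction on the dimension.
A \emph{link} is a tame space $\Sigma$ with a free circle action generated by a tame vector field $R$.
On the cone $C\Sigma$ we have the radial coordinate $\rho$, the function $u=\rho^2$, the fields $R$ and $E=\rho\,\partial_\rho$, and the $\CC^*$-action that they generate.

A \emph{chart} identifies an open set with a neighborhood of $B\times\{0\}$ in
\[B\times C\Sigma_1\times\dots\times C\Sigma_k,\]
where $B$ is open in some $\RR^d$.
The points of $B\times\{0\}$ are called \emph{central}; if $k=0$, they are \emph{regular}.
A \emph{tame space} is a compact space with a maximal atlas such that
\begin{itemize}
\item every point is central in some chart;
\item near a common central point, two charts differ by a map
$(b,x_i)\mapsto(b',\lambda_i\cdot x_i)$, where $b'$ and $\lambda_i\in\CC^*$ are smooth functions of $(b,u)=(b,u_1,\dots,u_k)$;
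\item at a noncentral point, polar coordinates in the factors with $x_i\ne0$, together with charts of their links, give a chart of the atlas.
\end{itemize}
A function is \emph{tame} if near each central point it is a smooth function of $(b,u)$.
A vector field is \emph{tame} if there it is a combination, with tame coefficients, of the fields $\partial/\partial b^a$, $E_i$, $R_i$; we denote these fields by $Z_\mu$.
Tame partitions of unity exist, and flows of tame fields preserve the atlas.

In all our spaces the cone factors are labeled by elements of a finite partially ordered set, called \emph{blocks}.
The factor with label $T$ is always $C\Sigma_T$, the factors of $\Sigma_T$ have smaller labels, and the labels of two factors of a chart have no common lower bound.
The central points of charts with a factor $T$ form the \emph{$T$-locus}.

We write $g^*$ for the cometric of a metric $g$.
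A metric on the regular set is \emph{tame}, with links $\sigma_T$, if each $\sigma_T$ is a circle-invariant tame metric on $\Sigma_T$, and near each central point
\begin{equation}\label{eq:tame}
g^*=\sum_i f_i\cdot(\partial_{\rho_i}^2+\rho_i^{-2}\sigma_i^*)+\sum_{\mu,\nu} q^{\mu\nu}Z_\mu Z_\nu .
\end{equation}
Here the coefficients are tame, $f_i>0$, and the part $(q^{ab})$ belonging to $B$ is positive definite.
The \emph{radius} $r_i=\rho_i/\sqrt{f_i}$ does not depend on the chart.
The radius of a smaller block is $r_i$ times its radius in $\sigma_i$.
(If $\Sigma_i$ is a circle, then $g$ does not determine $r_i$. In this case a radius with these two properties is regarded as a part of the structure.)
Tame cometrics with the same links can be glued by tame partitions of unity.

\parbf{Dunkl cones.}
A block of a reflection arrangement is a nonzero subspace $T$ on which the reflections with normals in $T$ act irreducibly and nontrivially.
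Blocks are ordered by inclusion.
For a mirror $H=\{z_H=0\}$ in $T$, let $P_H$ be the orthogonal projection to its normal line.
By Schur's lemma, $\sum P_H=a_T\cdot\id$.
Note that $T'\subsetneq T$ implies $a_{T'}<a_T$.
Dropping the index $T$, set
\[\Theta=\sum_H P_H\cdot\frac{dz_H}{z_H},\qquad \nabla=d-\kappa\,\Theta,\qquad \beta=1-\kappa a.\]
The position vector $x$ satisfies $\nabla x=\beta\cdot\id$.

We need the following result of \cite[Sections 2 and 3]{CHL}.
\emph{The connection $\nabla$ is flat and torsion-free.
If $\dim T\ge2$, it preserves a Hermitian form $h=h_\kappa$ on the complement of the mirrors that depends smoothly on $\kappa\ge0$, with $h_0$ the original form.
The form $h$ is positive definite for $\beta>0$; for $\beta=0$ it is positive semidefinite with kernel $\CC\cdot x$.}
If $\dim T=1$, we take $h=|x|^{-2\kappa}|dx|^2$.

For $\beta>0$ the space $(T,h)$ is a metric cone, flat off the mirrors.
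The squared distance to its vertex is $\Phi=h(x,x)/\beta^2$.
Decompositions of the following kind appear in \cite{CHL,dBP}; we give a proof because we need the dependence on $\kappa$.

\begin{thm}{Lemma}\label{lem:product}
Let $p\ne0$, and let $\Gamma$ be generated by the reflections fixing $p$.
Write $T=L\oplus T_1\oplus\dots\oplus T_k$, where $L$ is the fixed space of $\Gamma$ and the $T_i$ are blocks.
Suppose that $\beta\le1$ is positive or close to zero.
Then near $p$ there are $\Gamma$-equivariant holomorphic coordinates $(y,x_1,\dots,x_k)$, smooth in $\kappa$, in which $(\nabla,h)$ is the product of a constant structure on $L$ and the Dunkl cones $T_i$.
They are unique up to an affine change of $y$ and constant factors in the $x_i$.
\end{thm}

\parbf{Proof.}
Move the origin to $p$, and let $\nabla'$ be the product connection.
In any equivariant coordinates $\nabla$ and $\nabla'$ have the same residues, so $\nabla-\nabla'$ is a holomorphic $\Gamma$-invariant tensor.
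We have $0<\beta_i\le1$, and $\nabla'$ is preserved by the dilations
\[\delta_s(y,x_i)=(s\,y,\ s^{1/\beta_i}x_i).\]
In an invariant tensor with one upper index, every monomial with $\partial/\partial x_i$ contains $x_i$ or $dx_i$.
Therefore, if there are $q$ lower indices, then all monomials have degree at least $q-1$ with respect to $\delta_s$.
Similarly, the nonlinear monomials of an invariant vector field have degree at least $1$.

Let $X$ be the position vector from $p$.
The equation $\nabla_XZ=X$ has a regular singularity along each ray.
Its leading operator on fields of degree $m\ge1$ has nonzero eigenvalues $m$ and $m-\kappa a_i$.
So it has a unique holomorphic solution with $Z(p)=0$.
This solution is invariant, hence tangent to the mirrors.
Thus $\nabla Z-\id$ is a holomorphic vector-valued $1$-form; it is $\nabla$-closed and vanishes on $X$.
Cartan's formula, applied to its lowest term, gives $\nabla Z=\id$.
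In particular, the flow of $Z$ preserves $\nabla$.

The linear part of $Z$ generates $\delta_s$.
By the count of degrees, $\delta_s^{-1}\circ\exp(\log s\cdot Z)$ converges as $s\to0$, and the limit linearizes $Z$.
In these coordinates $\nabla-\nabla'$ is $\delta_s$-invariant and has degree at least $1$; so it vanishes.
All steps are analytic in $\kappa$.
A transition between two such systems preserves each mirror and commutes with the dilations, which gives the uniqueness.

For $\kappa>0$, the holonomy along the circle $e^{it}x_i$ is a nontrivial scalar on $T_i$ and the identity on the other factors.
So the factors are $h$-orthogonal.
A parallel endomorphism of the tangent bundle of $T_i$ extends across the mirrors, by the decomposition at their generic points.
Being homogeneous, it is constant; it commutes with every $P_H$, so it is scalar.
Thus $h$ restricts to a multiple of the form of $T_i$.
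The multiple is positive, and we remove it by rescaling $x_i$.
The case $\kappa=0$ is evident.
\qeds

\parbf{Dunkl links.}
We will need to go slightly past $\beta=0$.
Let $\dim T\ge2$.
The form $\vartheta=h(\cdot,x)/\beta$ is smooth in $\kappa$, and $\nabla\Re\vartheta=\Re h$.
Let us check that $\vartheta(x)>0$ also for $\beta=0$.
In this case $\vartheta(x)$ is a nonnegative constant.
By \ref{lem:product}, $\Re\vartheta$ is the differential of a continuous plurisubharmonic function on $T\setminus\{0\}$.
If $\vartheta(x)=0$, this function descends to the projective space; so it is constant, and $h=0$, a contradiction.

Therefore, for $\beta$ positive or close to zero we can define
\[\gamma=\frac{h}{\vartheta(x)}-\beta\cdot\frac{|\vartheta|^2}{\vartheta(x)^2},
\qquad
\eta=\frac{\Im\vartheta}{\vartheta(x)}.\]
Off the mirrors, $\gamma$ is a K\"ahler metric of holomorphic curvature $4\beta$ on $\PP T$, and $\eta$ is a connection form on $\Sigma_T=(T\setminus\{0\})/\RR_+$; here $R=ix$.
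If $\dim T=1$, put $\gamma=0$ and $\eta=d\arg x$.
For $\alpha>0$, consider the Sasakian metric
\begin{equation}\label{eq:link}
\sigma=\alpha\,\gamma+\alpha^2\eta^2 .
\end{equation}
For $\alpha=\beta$ it is the unit sphere of the Dunkl cone; we call it the \emph{Dunkl link}.
If $X,Y$ are orthonormal with horizontal parts $X',Y'$, then the standard formulas for Sasakian space forms read
\begin{equation}\label{eq:sasaki}
K(X,Y)=1-(1-\tfrac\beta\alpha)\bigl(|X'\wedge Y'|^2+3\langle iX',Y'\rangle^2\bigr),
\qquad
\frac{\langle\nabla_XR,Y\rangle^2}{|R|^2}=\langle iX',Y'\rangle^2 .
\end{equation}

In the coordinates of \ref{lem:product}, the position vector is $x_L+\sum(\beta/\beta_i)\,x_i$ for an affine field $x_L$ on $L$.
Taking for $B$ a hypersurface of $L$ transverse to $x_L$, we get a tame atlas on $\Sigma_T$, and similarly on $\PP T$.
The tensors $\gamma$ and $\eta$ are pulled back, by the developing maps of the factors, from smooth tensors invariant under $\prod\mathrm U(\dim T_i)$.
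By invariant theory \cite{schwarz}, such cometrics have the form \eqref{eq:tame}.
So $\sigma$ is tame, with $f_i=\vartheta(x)/\alpha$, and its links are Dunkl links.
The same holds for $\gamma$.

The atlas depends on $\kappa$.
Suppose that the links of smaller blocks are already identified for all $\kappa$ in an interval $I$.
Then these charts form an atlas on $I\times\Sigma_T$.
A circle-invariant tame field on it that projects to $\partial_\kappa$ will be called a \emph{gauge}.
Gauges exist by a partition of unity, and the flow of a gauge identifies the tame spaces $\Sigma_T$ for all $\kappa\in I$.

A \emph{space with Dunkl singularities} is a tame space with a tame metric whose links are Dunkl links of one weight $\kappa_0$, where $0<\kappa_0<1/a_T$ for all its blocks.
Near a central point, such a metric is pulled back by the developing maps from a smooth metric, called its \emph{standard model}.
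The space is \emph{negatively curved} if its standard models have negative sectional curvature.

\parbf{Proof of \ref{thm:main} modulo \ref{thm:completion}.}
Suppose $G$ is irreducible and $\dim V\ge2$.
Take $\kappa_0$ slightly larger than $1/a_V$.
Then $(\PP V,\gamma)$ has Dunkl singularities, and its standard models are complex hyperbolic.
Its regular set is $\PP W$, so the second statement follows.

For an irreducible group, $W$ is diffeomorphic to $\CC^*\times\PP W$.
In general, $W$ is a product of such spaces and a vector space.
Thus $W=\RR\times N$, where $N$ has a complete metric $g$ of nonpositive curvature.
The metric $dt^2+e^{2t}g$ is complete and has curvature at most $-1$.
\qeds

\parbf{Proof of \ref{thm:ball} modulo \ref{thm:completion}.}
Take as blocks the components of intersections of the $H_i$ that have irreducible normal arrangement, ordered by reverse inclusion.
The normal holonomy along such a component preserves each mirror, so it is scalar.
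Hence the ball models centered at the points of the manifold form a tame atlas.
The metric is tame, and its links are the round spheres; they correspond to $\kappa=0$.

Choose any gauges for small $\kappa\ge0$.
In each chart of a finite atlas, replace the links in \eqref{eq:tame} by the Dunkl links of weight $\kappa$, and glue the results by a tame partition of unity.
The standard models of the obtained metric depend smoothly on $\kappa$.
By compactness, they are negatively curved for small $\kappa>0$, and \ref{thm:completion} applies.
\qeds

\section{Shrinking theorem}

Fix $\kappa_0>0$ less than all the numbers $1/a_T$.
Fix $\eps_0>0$ less than half of every nonzero difference among $\kappa_0$ and these numbers.

\begin{thm}{Shrinking theorem}\label{thm:shrinking}
For each block $T$ there are a number $\kappa_T\in(1/a_T,\,1/a_T+\eps_0)$, a smooth positive function $\alpha(\kappa)\ge\beta$ equal to $\beta$ for $\kappa\le1/a_T-\eps_0$, and a gauge over $[\kappa_0,\kappa_T]$, such that the metrics $\sigma_{T,\kappa}$ defined by \eqref{eq:link} satisfy
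\[\partial_\kappa\sigma_{T,\kappa}\le-c\cdot\sigma_{T,\kappa}\]
for some $c>0$.
\end{thm}

By the choice of $\eps_0$, the links of $\sigma_{T,\kappa}$ are the metrics $\sigma_{T',\kappa}$ of the smaller blocks.

\parbf{Lines in a Dunkl cone.}
Let $L$ be an intersection of mirrors, possibly the whole $T$.
Denote by $L^\circ$ the set of its points that lie on no other mirrors.
The main step in the next proof is a twisted form of the classical area theorem.

\begin{thm}{Lemma}\label{lem:line}
Suppose $0<\beta<1$, $x\in L^\circ$, and $X\in L$ is not proportional to $x$.
Then the function $z\mapsto\Phi(x+zX)$ satisfies
\[\beta\,|\Phi_{zz}|<(1-\beta)\,\Phi_{z\bar z}\qquad\text{at }z=0.\]
\end{thm}

\parbf{Proof.}
Write $X=X_0+\lambda x$ with $h(X_0,x)=0$.
Passing from $X_0$ to $X$ adds $\beta^2|\lambda|^2\Phi$ to $\Phi_{z\bar z}$ and $-\beta(1-\beta)\lambda^2\Phi$ to $\Phi_{zz}$.
So it is enough to treat one value of $\lambda$ for which the two summands of $\Phi_{zz}$ have the same argument.
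We may therefore assume that $X\in L^\circ$.

The line leaves $L^\circ$ at a finite set $S$ of values of $z$.
The function $e=\Phi_{z\bar z}=h(X,X)$ is smooth off $S$.
By homogeneity, $e$ and $\Phi_{zz}$ are $O(|z|^{2\beta-2})$ at infinity.
By \ref{lem:product}, near $z_0\in S$ the function $\Phi$ is the sum of a smooth function and a subharmonic function of size $O(|z-z_0|^{2\beta'})$, where $\beta<\beta'<1$.
Hence
\begin{equation}\label{eq:mass}
\int_{|z-z_0|<\eps}e=O(\eps^{2\beta'}).
\end{equation}
The same lemma, homogeneity, and induction give
\begin{equation}\label{eq:lower}
h\ge c\,|x|^{2\beta-2}h_0 .
\end{equation}

\parit{No holomorphic forms.}
Fix $p\notin S$.
Over $\CC\setminus(S\cup\{p\})$, twist the flat unitary bundle $TL$ by the monodromy of $(z-p)^{-\beta}$.
A holomorphic $1$-form with values in this bundle is $Y(z)(z-p)^{-\beta}dz$, where $Y$ is a holomorphic $L$-valued function.
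If the form is square integrable, then \eqref{eq:lower} shows that $Y$ is entire and $\int|Y|^2(1+|z|)^{-2}<\infty$.
So $Y=0$.

For a closed square-integrable form $\psi$ set $I(\psi)=\|\psi^{1,0}\|^2-\|\psi^{0,1}\|^2$.
By the Stokes formula, $I$ does not change if we add a limit of differentials of compactly supported sections.
So it is equal to its value on the harmonic part of $\psi$.
That part is antiholomorphic; therefore $I(\psi)\le0$.

Consider the form $X(z-p)^{-1-\beta}dz$.
Near $p$ it is the differential of $F=\sum_{j\ge0}F_j(z-p)^{j-\beta}$, where the $F_j$ are parallel and $|F_0|^2=e(p)/\beta^2$.
Cut off $F$ inside the disc $|z-p|<\eps$.
We get a closed square-integrable form $\psi$, and the Stokes formula in the disc gives
\[0\ge I(\psi)=\int\limits_{|z-p|>\eps}\frac{e(z)}{|z-p|^{2+2\beta}}+\pi\sum_j(j-\beta)|F_j|^2\eps^{2(j-\beta)}
=\int\limits_{|z-p|>\eps}\frac{e(z)-e(p)}{|z-p|^{2+2\beta}}+o(1).\]
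In other words, the fractional Laplacian $(-\Delta)^\beta e$ is nonnegative off $S$.

\parit{Riesz representation.}
If $\chi$ is a test function cut off at scale $\eps$ around $z_0\in S$, then $|(-\Delta)^\beta\chi|\le C\eps^2(\eps+|z-z_0|)^{-2-2\beta}$.
By \eqref{eq:mass}, its integral against $e$ tends to zero with $\eps$.
So the distribution $(-\Delta)^\beta e$ is a nonnegative locally integrable function.
Since $e\to0$ at infinity, the Riesz decomposition theorem \cite[Chapter I]{landkof} gives
\[e(z)=\int|z-p|^{2\beta-2}\,d\mu(p)\]
for a nonzero absolutely continuous measure $\mu\ge0$.
It follows that
\[\Phi_{zz}=-\frac{1-\beta}{\beta}\int\frac{\bar z-\bar p}{z-p}\,|z-p|^{2\beta-2}\,d\mu(p);\]
indeed, both sides have the same distributional $\bar z$-derivative $e_z$ and vanish at infinity.
The lemma follows, since $\mu$ is not concentrated on a real line.
\qeds

\parbf{Proof of \ref{thm:shrinking}.}
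We use induction on $T$; the case $\dim T=1$ is immediate.
First let $\kappa$ run over a compact interval on which $0<\beta<1$.
We construct an explicit shrinking field $D$ and then replace it by a gauge at bounded distance from $D$.
This last property is included in the induction hypothesis.
A dot denotes $\partial_\kappa$, and $h$ is regarded as a Riemannian metric.

\parit{A shrinking field.}
Set
\[D=\partial_\kappa-\tfrac14\grad\dot\Phi-\tfrac{a}{2\beta^2}\,x.\]
Differentiating $d\Phi(x)=2\beta\Phi$ in $\kappa$, we get $D\Phi=0$.
Differentiating $\nabla^2\Phi=2h$, we get $\nabla^2\dot\Phi(X,X)+d\Phi(\Theta_XX)=2\dot h(X,X)$.
Therefore
\begin{equation}\label{eq:lie}
\cL_Dh(X,X)=\tfrac12d\Phi(\Theta_XX)-\tfrac a\beta|X|^2
=-\tfrac1{\kappa\beta}\bigl((1-\beta)\Phi_{z\bar z}+\beta\Re\Phi_{zz}\bigr).
\end{equation}
This form has $x$ in its kernel, so $D$ commutes with $\grad\Phi$; it also commutes with $R$.
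The form is negative on the tangent spaces of the link $\{\Phi=1\}$: apply \ref{lem:line}, or compute directly if $X=ix$.
The same definition and calculation work on each stratum $L^\circ$; denote the field there by $\partial_\kappa+v_L$.

\parit{Behavior near a stratum.}
Use the coordinates of \ref{lem:product}, with $\Phi=|y|^2+\sum\Phi_i$, and let $\rho$ be the distance to $L$.
An invariant holomorphic tensor with one upper and $q$ lower indices is bounded with respect to $h$.
Indeed, apply the dilation $\delta_\rho$ centered at the nearest point of $L$.
The norm of the tensor is $\rho^{1-q}$ times the norm of its pullback at unit distance from $L$.
The pullback has coefficients $O(\rho^{q-1})$, and at unit distance we use induction on the stratum.
Likewise, an invariant holomorphic vector field vanishing on $L$ is $O(\rho)$.

In these coordinates $\Theta=\sum\Theta_i+A$, where $A$ is holomorphic and invariant.
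Hence $d\Phi_i(A)=O(\rho)$.
By \eqref{eq:lower}, the norms of the $dx_i$ tend to zero with $\rho$.
So, up to $o(1)$, the form \eqref{eq:lie} is the direct sum of the corresponding form on $L$ and the forms
\[\tfrac12d\Phi_i\bigl((\Theta_i)_XX\bigr)-\tfrac a\beta|X|^2\le\bigl(\tfrac{a_i}{\beta_i}-\tfrac a\beta\bigr)|X|^2\]
on the factors.
Since $a_i/\beta_i<a/\beta$, compactness gives $\cL_D\sigma\le-c\,\sigma$ on the whole regular set of the link.

The original $\partial_\kappa$ equals $\partial_\kappa+Z$ in the product coordinates, where $Z$ is holomorphic and invariant.
Thus
\[D=\partial_\kappa+Z-\tfrac14\grad\Bigl(Z\Phi+\sum\dot\Phi_i\Bigr)-\tfrac a{2\beta^2}\,x,
\qquad
\grad(Z\Phi)=2Z+(\nabla Z)^{\mathsf T}\grad\Phi .\]
The tensor $\nabla Z$ is bounded, and the $y$-component of $Z$ has no terms linear in the $x_i$.
By the induction hypothesis, $-\tfrac14\grad\dot\Phi_i$ is absorbed by the gauge of $T_i$, up to $O(\rho)$.
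It follows that in a chart of $I\times\Sigma_T$ we have $D=\partial_\kappa+v_L+O(\rho)$.

\parit{A tame replacement.}
The field $D_L=\partial_\kappa+v_L-C\sum E_i$ is tame, and $D_L-D=O(\rho)$.
For large $C$ it strictly shrinks $\sigma$ near the central points: $v_L$ shrinks the directions of $B$, and $-C\sum E_i$ shrinks the cone factors.

Glue these fields and $D$ by a tame partition of unity, constructed for the strata in order of increasing dimension.
Near the compact part of a stratum that is not yet covered, use a fixed partition in $b$ and a cutoff $\chi(\rho)$ with $|\rho\chi'|\le\eps$ and small support.
Since $D_L-D=O(\rho)$, the derivatives of the partition contribute arbitrarily little to the Lie derivative.
Averaging over the circle, we get the required gauge.

\parit{Passing $\beta=0$.}
Take any gauge near $\kappa=1/a$.
In it, $\dot\gamma$ and $\dot\eta$ are horizontal and bounded with respect to $\gamma$, and
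\[\dot\sigma=\dot\alpha\,\gamma+2\alpha\dot\alpha\,\eta^2+\alpha\,\dot\gamma+2\alpha^2\eta\,\dot\eta .\]
So there is $C$ such that $\dot\sigma\le-\sigma$ whenever $\alpha\le1$ and $\dot\alpha\le-C\alpha$.
These conditions hold for $\alpha=\beta$ if $\beta$ is small and positive.
On an interval of such values we glue the two gauges by a cutoff in $\kappa$.
Then we continue $\alpha$ a little past $\kappa=1/a$, keeping $\alpha>0$, $\alpha\ge\beta$, and $\dot\alpha\le-C\alpha$.
\qeds

\section{Completion theorem}

Let $M$ be a negatively curved space with Dunkl singularities of weight $\kappa_0$.
We will modify the metric of $M$ together with all the metrics $\sigma_{T,\kappa}$ of \ref{thm:shrinking}, keeping the notation.

\parbf{Models.}
It is convenient to raise all indices of the curvature tensor.
If the covectors $\xi,\zeta$ are dual to $X,Y$, we set $\omega=\xi\wedge\zeta$ and $\cK(\omega)=\langle\Rm(X,Y)Y,X\rangle$.
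If we add to a cometric a tensor $P$ that vanishes to second order at a point, then $\cK(\omega)$ at this point changes by
\begin{equation}\label{eq:second}
\tfrac12\partial_Y^2P(\xi,\xi)+\tfrac12\partial_X^2P(\zeta,\zeta)-\partial_X\partial_YP(\xi,\zeta).
\end{equation}
On a product $B\times F$ we write $\omega=\omega_B+\omega_{BF}+\omega_F$.

\begin{thm}{Lemma}\label{lem:flat}
Let $(F,g_F)$ be a Riemannian manifold with a Killing field $R$ and a function $U$.
Consider on $B\times F$ a cometric
\[f(b,U)\,g_F^*+\sum q^{\mu\nu}(b,U)Z_\mu Z_\nu,\]
where the $Z_\mu$ are $\partial/\partial b^a$, $R$, and, if $F$ is a cone, $E$.
At a given point, replace $F$ by its tangent space, the fields by their $1$-jets, and $U$ by its $2$-jet.
The new cometric has the same $1$-jet, and its curvature $\cK'$ satisfies
\[\cK(\omega)=\cK'(\omega)+f^3\cK_F(\omega_F).\]
\end{thm}

\parbf{Proof.}
In normal coordinates on $F$, the quadratic term of $g_F^*(\xi,\xi)$ is $\tfrac13\langle\Rm(\xi,x)x,\xi\rangle$, that of $R$ is $-\tfrac13\Rm(R,x)x$, and $E$ has none.
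Scale $g_F$ so that $f=1$ at the point.
The $F$-component of $X$ is $\xi_F$ plus a combination of $R$ and $E$, and $\Rm(E,\cdot)=0$.
Therefore the difference of the cometrics has quadratic term
\[P(\xi,\xi)=\langle\Rm(\xi_F-\tfrac23X_F,x)x,\xi_F\rangle .\]
Choose the basis of the plane so that $Y_F=\zeta_F$ modulo $E$.
In \eqref{eq:second} the terms with $X_F$ cancel, and $\langle\Rm(\xi_F,\zeta_F)\zeta_F,\xi_F\rangle$ remains.
\qeds

Suppose a number $N_T$ is chosen for each block.
A \emph{model} of a chart is the smooth Riemannian manifold obtained as follows.
Keep the coefficients in \eqref{eq:tame}, and replace each factor $C\Sigma_T$ by the Euclidean space of the same dimension with
\[u=|x|^2,\qquad E=x,\qquad R=\Lambda x,\]
where $\Lambda$ is any skew operator of Hilbert--Schmidt norm at most $N_T$.
The standard model has $\Lambda=i\beta_T$.
Changes of charts induce isometries of models.

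We say that an inequality \emph{holds} on a tame space if it holds at the central points of all models.
Regular points are central, so it then holds for the metric itself.
We aim at the following inequalities, where $X,Y$ are orthonormal:
\begin{align}
&K<0&&\text{for }M;\label{eq:M}\\
&K<1,\qquad |\nabla R|^2+2|R|^2<N_T^2&&\text{for every }\sigma_{T,\kappa};\label{eq:good}\\
&K(X,Y)+3\,\frac{\langle\nabla_XR,Y\rangle^2}{|R|^2}<\frac{\langle R,X\rangle^2+\langle R,Y\rangle^2}{|R|^2}&&\text{for }\sigma_{T,\kappa_T}.\label{eq:last}
\end{align}
A link satisfying \eqref{eq:good} is called \emph{good}.
This means that the cones over its models have nonpositive curvature, and that on these cones $\Lambda=\nabla R$ has norm less than $N_T$.
Note that $R=\Lambda E$ on a cone.

Suppose one of these inequalities holds at a central point $p$.
The models form a compact family, so it holds with a margin in all models on a neighborhood of $p$.
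By \ref{lem:flat}, \emph{it then holds at all points of this neighborhood, whichever good links are inserted in \eqref{eq:tame}.}
We call this remark \emph{propagation}.
In particular, on a space with good links the inequality holds with a uniform margin in all models of a finite atlas, and it survives small changes of the coefficients.

\parbf{Surgery.}
Fix a block $T$.
On $M$ and on each larger link, choose a function $w$, defined off the loci of larger blocks, with the following form near each central point.
If there is a factor $T$, then $w$ is $u_T$ times a positive tame function.
If there is a factor larger than $T$, then $w$ is pulled back from its link.
Otherwise $w$ is tame and positive.
Such functions exist by induction and partitions of unity; on links we take them circle-invariant and independent of $\kappa$.

For small $w_0$, the tube $\{0<w<w_0\}$ is fibered by copies of $\Sigma_T$, with the circle as structure group.
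Let $\tilde\sigma_w$ be a family of invariant tame metrics on $\Sigma_T$ that have the same links as the current metric $\sigma_T$ and equal $\sigma_T$ for $w\ge w_0$.
A \emph{surgery} adds
\[r_T^{-2}(\tilde\sigma_w^*-\sigma_T^*)\]
to the cometrics of $M$ and of all larger links, for all $\kappa$.
The result is tame if for small $w$ the metric $\tilde\sigma_w$ is a fixed metric times a smooth function of $w$.

Near the locus of a larger block, a surgery changes only the link in \eqref{eq:tame}.
So, by propagation and induction on the larger block, it suffices to check our inequalities in finitely many charts with a factor $T$.
Taking $w_0$ small, we may work as close to their centers as we wish.

\parbf{Preparation.}
Initially \eqref{eq:M} is known only in the standard models.
By \eqref{eq:sasaki}, in these models $K<1$ and \eqref{eq:last} hold once the link is multiplied by any constant $1+\delta>1$; here we use $\alpha\ge\beta$ and $\beta(\kappa_T)<0$.
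Choose the numbers $N_T$, starting from the smallest blocks, so that the second inequality in \eqref{eq:good} holds in all models.
The changes below are $C^1$-small and have small $\kappa$-derivative.
So this inequality and the conclusion of \ref{thm:shrinking} will persist.

Treat the blocks from the largest to the smallest.
Assume that the inequalities hold for $M$ and the links of the treated blocks, in all models that are standard in the untreated factors.
Let $T$ be the next block, and let $F$ denote its factor.

Let us see how the curvature at a central point depends on the operator $\Lambda$ of this factor.
Rotating $F$ by an angle that depends on $b$, we may assume that the terms of \eqref{eq:tame} containing $\Lambda$ vanish to second order at the point.
By \eqref{eq:second}, their contribution to $\cK(\omega)$ is a multiple of $\langle\Lambda\xi_F,\zeta_F\rangle$.
The same is true for $\langle\nabla_XR,Y\rangle$, where $R$ is the field of a larger link.
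So for $|\omega|=1$, a change of $\Lambda$ affects the curvature inequalities by at most $C|\omega_F|$.

Perform the surgery with $\tilde\sigma_w^*=(1-Aw\chi(w))\,\sigma_T^*$.
Here $A$ is a constant, and $\chi$ is a cutoff equal to $1$ near $0$, supported in $[0,\eps]$, with $|w\chi'|+|w^2\chi''|\le\eps$.
In a model, the added tensor is $-A\chi\,|x\wedge\xi_F|^2$ times a positive smooth function.
By \eqref{eq:second}, the curvature changes by at most $-cA\chi|\omega_F|^2+o(1)$ as $\eps\to0$.
Take $A$ large and then $\eps$ small.
The old inequalities persist, and on the $T$-locus they now hold for all $\Lambda$.

Next multiply the link by a function of $w$ that goes from $1$ to $1+\delta$ as $w$ decreases from $2w_1$ to $w_1$.
The new link is good in the models that are standard in the smaller blocks.
If $w_1$ is small, propagation takes care of the region $w\le w_1$.
If then $\delta$ is small, the remaining change is harmless.
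This completes the step.
When all blocks are treated, \eqref{eq:M}--\eqref{eq:last} hold.

\parbf{Narrowing.}
Now we treat the blocks from the smallest to the largest.
The step for $T$ replaces its link, in $M$ and in all larger links, by one narrow metric independent of $\kappa$.
Thus at the start of this step the family $\sigma_\theta=\sigma_{T,\theta}$, $\kappa_0\le\theta\le\kappa_T$, has links independent of $\theta$.

Fix once and for all a smooth odd function $\ell$ and a smooth positive even function $\hat\ell$ such that
\begin{gather*}
\ell'(0)>0,\quad \ell'''(0)>0,\quad \ell''>0\text{ on }(0,2),\quad \ell'=1\text{ on }[2,\infty),\\
\hat\ell''>0\text{ on }[0,2),\quad \hat\ell=\ell\text{ on }[1,\infty).
\end{gather*}

\parit{Prolongation of the family.}
Suppose $\dim T\ge2$, and let $\sigma=\sigma_{\kappa_T}$.
Replacing $\sigma^*$ by $\sigma^*+tR^2$ is a Cheeger deformation \cite{cheeger}.
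By O'Neill's formula, it adds $3t\langle\nabla_XR,Y\rangle^2/(1+t|R|^2)$ to $\cK(\omega)$.
It does not decrease $|\omega|$, and it does not increase $|R|$ or $|\nabla R|$.
So by \eqref{eq:last}, there is $\delta>0$ such that the links with cometrics
\[(1+\delta t)\,\sigma^*+t\eps^{-2}R^2,\qquad 0\le t\le1,\]
are good for every $\eps>0$.
They strictly decrease in $t$.
Append them to the family and smooth the corner at $\kappa_T$.
The last metric $\sigma_{\theta_1}$ has cometric $\bar\sigma^*+\eps^{-2}R^2$, where $\bar\sigma^*=(1+\delta)\sigma^*$.

To choose $\eps$, consider the \emph{cap}: the space $[0,\infty)\times\Sigma_T$, with the circles over $\rho=0$ collapsed and the cometric
\begin{equation}\label{eq:cap}
\partial_\rho^2+\hat\ell^{-2}\bar\sigma^*+(\eps\ell)^{-2}R^2 .
\end{equation}
It is tame; at $\rho=0$ it has a new cone factor whose link is a circle, and for this factor we use only the model with its actual $\Lambda$.
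For $\rho\ge2$ the cap is the cone over $\sigma_{\theta_1}$, with radial coordinate $\ell$.

We claim that for small $\eps$ the models of the cap have negative curvature where $\rho<2$.
By \eqref{eq:last} and O'Neill's formula, the models of the quotient $Y=(\Sigma_T,\bar\sigma)/\mathbb S^1$ have negative curvature.
Use charts with $R=\partial_\varphi$, and take $\eps\varphi$ as a coordinate.
As $\eps\to0$, the models of the cap converge to warped products $\mathbb D\times_{\hat\ell}Y$, where $\mathbb D$ is the surface of revolution with profile $\ell$.
For $\rho\le\tfrac32$ these have negative curvature \cite{BO}.
For $\rho\ge1$ the cap is $d\rho^2+\ell^2\sigma_{\theta_1}$.
The models of $\sigma_{\theta_1}$ converge to those of $Y\times\RR$, so their curvature is eventually less than $\ell'(1)^2$.
The claim follows, and we fix such $\eps$.

If $\dim T=1$, no prolongation is needed; put $\theta_1=\kappa_T$.

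\parit{Slow change.}
Set $t=-\tfrac12\log w$, and perform the surgery with $\tilde\sigma_w=\sigma_\theta$, where
\[\theta=\kappa+(\theta_1-\kappa)\,\psi(t).\]
Here $\psi$ is nondecreasing, $\psi=0$ for $t\le t_0$, and $\psi=1$ for large $t$.
First we fix a large $t_0$.
Then we choose $\psi$ with $|\psi'|+|\psi''|$ very small and $\psi''\le\psi'/2$ for $t\ge t_0+1$.
For $t\le t_0+1$ the change is small with two derivatives, so we may assume $t\ge t_0+1$.
Set $\mu=|\theta'|+|\theta''|$; then $\theta'-\theta''\ge\mu/3$.

By \ref{lem:flat}, we can replace the other cone factors, and the cone factors in a finite atlas of $\Sigma_T$, by Euclidean spaces.
(For the latter we use that their links do not depend on $\theta$.)
We get a compact family of smooth data on $B\times F$, where $F=(0,\rho_0)\times\Sigma$ and $\Sigma$ is a model of the link.
In these models $S=-\tfrac12\sigma_\theta^{-1}\partial_\theta\sigma_\theta$ is uniformly positive; see the last paragraph of this step.

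First consider the metric $d\rho^2+\rho^2\sigma_\theta$ on $F$ alone, with $t=\mathrm{const}-\log\rho$.
Its spheres have shape operator $(1+\theta'S)/\rho$.
By the Riccati equation, the radial curvature is
\[-\rho^{-2}\bigl((\theta'-\theta'')S+O(\mu^2)\bigr).\]
The Codazzi terms are $O(\mu\rho^{-2})$.
By the Gauss equation and \eqref{eq:good}, the tangential curvature is at most $-c\rho^{-2}$.
So, for small $\mu$, this metric has curvature at most $-c\mu\rho^{-2}$.

Now take a point of $B\times F$ with $b=b_0$ and $\rho=s$.
Compare our metric with the \emph{frozen} one, in which $\theta$ keeps its value at this point.
Substitute $b=b_0+s\hat b$ and $\rho=s\hat\rho$.
Then
\[s^2g^*=f\cdot(\partial_{\hat\rho}^2+\hat\rho^{-2}\sigma_\theta^*)+q^{ab}\hat\partial_a\hat\partial_b+2s\,q^{aZ}\hat\partial_aZ+s^2q^{ZZ'}ZZ',\qquad Z,Z'\in\{E,R\},\]
and the coefficients depend on $(s\hat b,s^2\hat\rho^2)$.
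The curvature of this cometric at our point is a smooth function of $s$, $\theta'$, $\theta''$, and the other data.
For $s=0$ it is the curvature of the product of a flat $B$ with the fiber just considered.
Choose the coordinates so that the first derivatives of $q^{ab}(\cdot,0)$ vanish at $b_0$.
Then each term of order $s$ contains exactly one $\hat b$ or one $\hat\partial_a$, so it contributes only to the components with exactly one $B$-index.

The difference between the two curvatures vanishes if $\theta'=\theta''=0$.
Hence, in the original scale and for $|\omega|=1$, it equals the difference for the fibers, up to $O(\mu)\cdot(1+|\omega_F|/\rho)$.
Apply \ref{lem:flat} to the frozen metric.
We get
\[\cK(\omega)\le\cK'(\omega)-c\mu\rho^{-2}|\omega_F|^2+C\mu\,(1+|\omega_F|/\rho)\le\cK'(\omega)+C'\mu,\]
where $\cK'$ is the curvature of an old model.
The same rescaling shows that the covariant derivative of a tame field changes by $O(\mu)$.
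So \eqref{eq:M}--\eqref{eq:last} persist.
On the $T$-locus itself the coefficients have not changed.

It remains to check that the larger links still shrink.
Differentiate \eqref{eq:tame}:
\[\dot g^*=\sum\dot f_i\cdot(\partial_{\rho_i}^2+\rho_i^{-2}\sigma_i^*)+\sum\dot q^{\mu\nu}Z_\mu Z_\nu+\sum r_i^{-2}\dot\sigma_i^* .\]
If $\dot g^*\ge cg^*$, then evaluation on $d\rho_i$ and $db^a$ gives $\dot f_i>0$ and $(\dot q^{ab})>0$ at the central points.
So the first two sums together are uniformly positive near the center, for any good links and in any model.
This justifies the claim about $S$.
After the surgery the third sum is still nonnegative, because $\theta$ is nondecreasing in $\kappa$; near larger loci we use induction.
The step is complete.

\medskip

From now on only $M$ is modified.
It satisfies \eqref{eq:M}, its links are good, and each link other than a circle has a cap.

\parbf{Walls.}
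A \emph{wall} is the locus of a block whose link is a circle.
For such a factor we now use only the model with its actual $\Lambda$; its variable is denoted by $z\in\RR^2$.
Inserting a cap creates a wall that is locally a Riemannian product.
So some curvatures will vanish on walls, and we have to record how fast.

Each wall will come with a local product decomposition, one of whose factors may be a point.
We use only \emph{adapted} charts.
In such a chart, the wall factors are the edges of a tree, and the coordinates $b^a$ and the other cone factors are distributed among its vertices.
Each wall cuts the tree into two \emph{sides}, and the variables on these sides give its product decomposition.
At present each wall has an empty side.

A wall is \emph{split} if, after a change of chart that is the identity on the wall,
\begin{equation}\label{eq:split}
g^*=\partial_\rho^2+\rho^{-2}\sigma^*+Q_1+Q_2+O_4 .
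\end{equation}
Here $Q_j$ involves only the variables and fields of side $j$, and the function $u$ and the field $R$ of the wall.
The term $O_4$, as a function on the cotangent bundle, vanishes to fourth order in $z$ and its momentum.
In every model, a split wall is a totally geodesic product.
Moreover, its normal curvature and the form $\langle\Rm(\cdot,n)n,\cdot\rangle$, for a unit normal $n$, are sums of tensors on the two factors.

For two coordinates $i,j$ of a model, let $m_{ij}$ be the product of $|z|$ over all walls that have $i$ and $j$ on opposite sides.
Set
\[\|\omega\|^2=\sum m_{ij}^2\,\omega_{ij}^2 .\]
Another adapted chart gives an equivalent norm, since on each wall the Jacobi matrix is block diagonal with respect to the two sides and $z$.
We call a metric \emph{strict} if all its walls are split and each point has a chart in all of whose models $\cK(\omega)\le-c\|\omega\|^2$.
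Propagation applies to this inequality as well.
A strict metric has negative curvature on the regular set.

If the walls are split, then the component $\cK^{ijkl}$ vanishes on each wall separating $i$ from $j$.
By the symmetry $z\mapsto-z$, it vanishes to second order if the wall also separates $k$ from $l$.
So Hadamard's lemma gives the following rule.
\begin{itemize}
\item[$(*)$] \emph{In a family of metrics with split walls, if the change of $\cK^{ijkl}$ is $O(\delta)$ together with its derivatives in the wall variables, then it is $O(\delta)\cdot m_{ij}m_{kl}$.}
\end{itemize}

\parit{Fermi charts.}
Suppose no block larger than $T$ occurs in the space; then the $T$-locus is compact.
The geodesics normal to it define charts in which
\begin{equation}\label{eq:fermi}
g^*=\partial_\rho^2+\phi(b,u)\,\rho^{-2}\sigma^*+Q(b,u),\qquad\phi(b,0)=1 .
\end{equation}
Here $b$ includes the other cone factors, and $Q$ is built from $R$ and the directions of $b$.
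Indeed, these geodesics have zero momenta along all links.
So they are governed by smooth equations for the $b^a$, the $\rho_i$, and the angles of rotation of the factors, symmetric under each $\rho_i\mapsto-\rho_i$.
Hence the change of chart has the required form.
Two Fermi charts differ by a change of $b$ and a rotation of the cone that depends on $b$.
If the link is a circle, we absorb $\phi-1$ into $Q$.
In particular, a wall with an empty side is split, so our present metric is strict.

Denote by $Q'$ the restriction of $\partial_uQ$ to the covectors of $B$, and by $m_{Fa}$ the value of $m_{ia}$ for $i$ in the factor $T$.
For a strict metric, \eqref{eq:second} applied to the planes containing a normal direction gives
\begin{equation}\label{eq:Q}
Q'(\xi,\xi)\le-c\sum m_{Fa}^2\,\xi_a^2\qquad\text{at }u=0 .
\end{equation}

Both remaining operations change the first two terms of \eqref{eq:fermi} and substitute functions of the radial variable for $u$ in $\phi$ and $Q$.
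Let us check that \emph{such an operation keeps every other wall split}.
Suppose $T$ is on side $1$ of a wall, and let $H_1$ be the sum of the first three terms of \eqref{eq:split}.
The geodesics normal to the $T$-locus do not feel $Q_2$, so up to $O_4$ the Fermi chart can be constructed from $H_1$.
In this chart $g^*=H_1+Q_2+O_4$, where $H_1$ involves only side $1$ and $z$, and $Q_2$ depends on side $1$ only through the squared radius of the wall.
The operation preserves this form.
Passing to the Fermi chart of the wall for the new $H_1$, we recover \eqref{eq:split}.

\parbf{Inserting the caps.}
Assume that the metric is strict, and let $T$ be a maximal remaining block whose link is not a circle.
For small $s>0$, replace the vertex of the cone in \eqref{eq:fermi} by the cap $F$, so that the old radial coordinate is $s\ell(\rho)$.
Set $U=\ell^2$, and use the cometric
\[s^{-2}\Bigl[\partial_\rho^2+\phi(b,s^2\chi U)\cdot\bigl(\hat\ell^{-2}\bar\sigma^*+(\eps\ell)^{-2}R^2\bigr)\Bigr]+Q(b,s^2U),\]
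where $\chi(\rho)=0$ near $0$ and $\chi(\rho)=1$ for $\rho\ge1$.
For $\rho\ge2$ it is the old cometric, and the regular set keeps its diffeomorphism type.
The set $\rho=0$ is a new wall, with the variables of $Y$ on one side and all the old ones on the other.
Thanks to $\chi$, this wall is split.

Let us show that the new metric is strict for small $s$.
Pass to the models of a finite atlas of $\{\rho\le3\}$, and multiply the coordinates on $F$ by $s$.
Suppose first that $\phi=1$, and apply \ref{lem:flat}.
The function $s^2U$, its gradient, and the field $R$ are $O(s)$, while the Hessian of $s^2U$ and $\nabla R$ do not depend on $s$.
The factor $\phi$ adds a tensor along $F$ whose $j$-th derivatives along $F$ are $O(s^{2-j})$.
This changes the components with four $F$-indices by a bounded amount and the others by $O(s)$.
Using $(*)$, we get
\[\cK(\omega)=s^{-2}\phi^3\cK_F(\omega_F)+\cK_0(\omega)+O(s)\|\omega\|^2,\]
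where $\cK_F\le0$ is the curvature of the cap, and $\cK_0$ is a smooth tensor independent of $s$.

For $\rho\ge2$, Lemma \ref{lem:flat} says that $\cK_0$ is the curvature of an old model at a point of the $T$-locus.
So $\cK_0(\omega)\le-c\|\omega\|^2$ there.
By $(*)$, the same holds for $\rho\ge2-\delta$ with some $\delta>0$.

For $\rho\le2-\delta$ we have $\cK_F(\omega_F)\le-c|\omega_F|^2$.
By \eqref{eq:second}, as in the preparation step,
\[\cK_0(\omega)=\cK_B(\omega_B)+\tfrac12(Q'\otimes\nabla^2U)(\omega_{BF})+O\bigl(\|\omega_B\|\,|\omega_F|+|\omega_F|^2\bigr),\]
where $\cK_B$ is the curvature of the old locus.
The first term is at most $-c\|\omega_B\|^2$.
The Hessian $\nabla^2U$ is positive for $\rho>0$; near $\rho=0$ it is at least $c\,(|dz|^2+\rho^2g_Y)$.
Together with \eqref{eq:Q}, this bounds the second term by $-c\|\omega_{BF}\|^2$.
For small $s$ the error is absorbed by these terms and $s^{-2}\cK_F$.

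So the metric is strict.
After finitely many such steps all singularities are walls.

\parbf{Pushing a wall.}
Let us show that a strict metric $g$ can be changed in an arbitrarily thin tube around a wall so that it remains strict, the new metric is at least $(1-\eps)g$, the volume grows by less than $\eps$, and the distance from the boundary of the tube to the wall exceeds $1/\eps$.

Use \eqref{eq:fermi} with $\phi=1$ in the tube $\rho\le\rho_0$.
Let $\psi$ be a smooth nondecreasing function with $\psi(t)=t$ for $t\le\tfrac12$ and $\psi(t)=1$ for $t\ge2$.
For $0<\delta\ll s\ll\rho_0$, set
\[\nu=\psi\Bigl(\tfrac1s\sqrt{\delta^2+\rho^2}\Bigr),\qquad
U=\int_0^\rho\frac{2\rho\,d\rho}{\nu},\qquad y=\frac\rho\nu,\]
and consider the cometric
\[\nu^2\partial_\rho^2+\rho^{-2}\sigma^*+Q(b,U).\]
It is tame, with a shorter circle as link, and the wall is still split.
Note that $y$ is comparable to the increasing function $\rho\cdot\max\{1,\,s/\sqrt{\delta^2+\rho^2}\}$.
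Hence, with absolute constants,
\[y\le C\rho_0,\qquad U\le C\nu y^2,\qquad |U-\rho^2|\le Cs^2 .\]
For $\rho\ge2s$ the difference $U-\rho^2$ is constant.
We cut it off on $[\rho_0/2,\rho_0]$; by $(*)$, this is harmless for small $s$.
The tube has volume $O(\rho_0^2)$, and the new cometric is at most $(1+Cs^2)g^*$.
The width $\int d\rho/\nu$ of the tube tends to infinity as $\delta\to0$.
It remains to prove strictness for small $\rho_0$.

\parit{Reduction to a compact family.}
The surface with cometric $\nu^2\partial_\rho^2+\rho^{-2}\sigma^*$ has curvature $-\nu\nu'/\rho\le0$.
On it, $|dU|=2\rho$, $\nabla^2U=2\nu\cdot\id$, and $\nabla R=\nu\Lambda$, where $\Lambda$ is the old operator of the wall.
By \ref{lem:flat}, we may replace it by the Euclidean plane $F$ with
\[U=\nu\,(|z|^2+c_0y^2),\qquad R=\nu\Lambda z,\]
and work at the point $z=(y,0)$.
The constant $c_0$ is bounded.
Now regard $\nu\in[0,1]$, $y$, and $c_0$ as independent parameters; the curvature is a smooth function of them.

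Write $\omega_B=\omega_0+\omega_\times$, where $\omega_\times$ consists of the components with indices on opposite sides of our wall.
Until the end of the estimate, $\|\cdot\|$ and $(*)$ refer only to the other walls.
Since $\nu y=\rho$, it suffices to show that for small $y$
\begin{equation}\label{eq:goal}
\cK(\omega)\le-c\,\bigl(\|\omega_0\|^2+\nu\|\omega_{BF}\|^2+\nu^2|\omega_F|^2+\nu^2y^2\|\omega_\times\|^2\bigr).
\end{equation}
For $y=0$, by \eqref{eq:second}, the curvature is the old curvature on the wall, evaluated on covectors whose $F$-components are multiplied by $\sqrt\nu$.
So \eqref{eq:goal} holds for $y=0$.
Let us estimate how the components change when $y$ grows.

\parit{Components with an $F$-index.}
For $\nu=0$ the metric is the product of the wall and the plane.
The term of the cometric linear in $\nu$ has no $FF$-part, and its $BF$-part is linear in $z$.
So the components with one or two $F$-indices are $O(\nu)$, and those with three or four are $O(\nu^2)$.
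Their changes are $O(\nu y)$ and $O(\nu^2y)$, respectively.

Suppose in addition that $i$ and $j$ are on opposite sides; let $l$ be an $F$-index.
Then we claim that $\cK^{ijkl}=O(\nu^2y^2)$.
By \eqref{eq:split}, the term linear in $\nu$ is a sum of two terms, each involving one side, up to a rotation of $F$ that depends on $b$.
So this component is $O(\nu^2)$.
It vanishes for $y=0$, since the wall is split.
If $k$ is an $F$-index, then it is even in $y$.
Otherwise its $y$-derivative at $0$ is a component of the normal covariant derivative of $\Rm$.
By the second Bianchi identity, this derivative is a combination of $\nabla_i\Rm(j,n,k,l)$ and $\nabla_j\Rm(n,i,k,l)$.
Both vanish, because the tensor being differentiated is a sum of tensors on the two factors of the wall.
The claim follows.

By $(*)$, all these changes together are at most $Cy$ times the bracket in \eqref{eq:goal}.

\parit{Components without $F$-indices.}
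Let $\cK_U$ be the curvature of the cometric induced by $Q(\cdot,U)$ on $B$.
O'Neill's formula for the quotient by $R$ and the Gauss equation for the levels of $U$ give
\[\cK(\omega_B)\le\cK_U(\omega_B)-\nu^2y^2\bigl(Q'(\xi,\xi)Q'(\zeta,\zeta)-Q'(\xi,\zeta)^2\bigr),\]
where $\omega_B=\xi\wedge\zeta$.
The inequality \eqref{eq:Q} persists for small $u$, since on any other wall the components of $Q'$ with an index behind that wall vanish for all $u$.
Since the walls form a tree, $m_{Fi}m_{Fj}=m_{ij}$ for $i$ and $j$ on opposite sides.
So the second term is at most $-c\nu^2y^2\|\omega_\times\|^2$.

By \eqref{eq:split}, the induced cometric is a product up to $O(U^2)$.
Hence $\cK_U(\omega_B)$ exceeds its value for $U=0$ by at most
\[CU\|\omega_0\|^2+CU^2\|\omega_B\|^2 .\]
Since $U\le C\nu y^2$, this is at most $C'y^2$ times the bracket in \eqref{eq:goal}.
Thus \eqref{eq:goal} holds for small $y$, and the new metric is strict.

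\parbf{Proof of \ref{thm:completion}.}
After preparation, narrowing, and insertion of the caps, we have a strict metric $g_0$ on a compact space whose singularities are walls.
Its regular set is diffeomorphic to that of $M$.
Push the walls in cyclic order, using $\eps=2^{-n-2}$ at step $n$ and tubes that shrink to the walls.
We get strict metrics $g_1,g_2,\dots$ that stabilize on each compact subset of the regular set.
The limit $g_\infty$ is smooth, has negative curvature and finite volume, and $g_\infty\ge\tfrac12g_n$ for every $n$.

Suppose a divergent curve has finite $g_\infty$-length.
Then its $g_0$-length is finite, so it converges to a point of a wall.
This wall was pushed infinitely many times.
So the $g_n$-lengths of the curve are unbounded, a contradiction.
Thus $g_\infty$ is complete.
\qeds

\section{Postscript}

Here are the limits of the argument.

\parbf{The flat metric.}
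We change the metric on $W$, so we do not prove the $\CAT(0)$ conjecture of \cite{PP26}.
Nor does that conjecture directly give a proper action, since the braid group fixes the vertex of the completion.

\parbf{Further properties.}
We do not claim that our metrics are K\"ahler or have curvature bounded below.
The caps are inserted one at a time, so the metric need not be $G$-invariant; this is why we let the full braid group act on a power of $\tilde W$.

\parbf{Infinite Coxeter groups.}
According to recent preprints, all Artin groups satisfy the $K(\pi,1)$-conjecture \cite{OA1}, but some of them have no proper cocompact action on a $\CAT(0)$ space \cite{OA2}.
One may still ask whether every Artin group acts properly on a Hadamard manifold.
Our construction needs a compact negatively curved space with Dunkl singularities to start from, and we do not have one for a general Coxeter group.

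\end{document}
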